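\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\defi}[1]{{\upshape\sffamily #1}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\bw}{\textstyle\bigwedge}
\newcommand{\oo}{\otimes}
\newcommand{\lra}{\longrightarrow}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\tw}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\ct}{ct}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\triv}{\mathrm{triv}}

\newtheorem{theorem}{Theorem}[section]
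\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Local cohomology for nilpotent orbit closures]{Local cohomology and Lyubeznik numbers for nilpotent orbit closures}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We describe the local cohomology groups with support in the closure of any nilpotent orbit of a complex semisimple Lie algebra, together with all their iterations. They are semisimple $\D$-modules. The Springer correspondence matches them with the syzygies of an ideal of polynomials on the Cartan subalgebra, which in type $A$ is a Specht ideal. This expresses the Lyubeznik numbers at every point of every nilpotent orbit closure in terms of one equivariant Betti table, and gives closed formulas for several infinite families. With a convolution algebra in place of the polynomial ring, the same method computes composition factors, weights and Lyubeznik numbers for Schubert varieties in any flag variety, and for orbit closures of Dynkin quivers.
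\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We fix a complex semisimple Lie algebra $\g$ of rank $r$, with adjoint group $G$, Cartan subalgebra $\h$ and Weyl group $W$. We write $N$ for the number of positive roots, so that $\dim\g=2N+r$. The \defi{nilpotent cone} $\NN\subset\g$ has dimension $2N$ and is a finite union of $G$-orbits. We let $R=\C[\g]$, and for a closed $G$-stable subset $Z\subseteq\NN$ we write $H^{\bullet}_Z(-)$ for \defi{local cohomology with support in $Z$}. Our aim is to describe the groups
\begin{equation}\label{eq:iterated}
H^{\bullet}_{Z_1}(H^{\bullet}_{Z_2}(\cdots H^{\bullet}_{Z_s}(R)\cdots))
\end{equation}
as modules over the Weyl algebra $\D$ of $\g$, and to extract from them the Lyubeznik numbers of all nilpotent orbit closures. For $\g=\mf{sl}_n$, these closures are the varieties of nilpotent matrices $x$ with prescribed bounds on the ranks of $x,x^2,x^3,\dots$.

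For determinantal varieties, the composition factors of local cohomology were found by Raicu and Weyman \cite{RW}. L\H{o}rincz and Raicu \cite{LR} went on to compute the iterated groups and the Lyubeznik numbers, as asked by Hochster. Perlman has since treated Pfaffian rings \cite{Per1}, and has found the composition factors and weights for Schubert varieties in Grassmannians \cite{Per2}. For nilpotent orbits, the cases we know of are those covered by general results: the cone $\NN$ is a complete intersection, and the closure of a minimal orbit has an isolated singularity, so that \cite{GS} applies.

Our answer is expressed through the Springer correspondence, which we recall in Section~\ref{subsec:springer}. It attaches to each finite dimensional representation $V$ of $W$ a semisimple $\D$-module $D(V)$ supported in $\NN$. The functor $D$ is additive, and takes distinct irreducible representations to distinct simple modules. For each orbit $O$ there is an irreducible representation $\sigma_O$ such that $D(\sigma_O)$ is the intersection homology $\D$-module of $\ol{O}$. All representations of $W$ are defined over $\Q$, and we take them over $\Q$. We let $S$ be the polynomial ring over $\Q$ generated by the roots, so that $S\oo\C=\C[\h]$, and we define
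\[J_O=\mbox{the ideal generated by the $\sigma_O$-isotypic component of }S.\]
We show in Proposition~\ref{prop:ideal} that $J_O$ is generated by a single copy of $\sigma_O$, in degree $d_O=N-\frac12\dim O$. This copy is the span of the Joseph polynomials of $O$ \cite{Jos}. If $\g=\mf{sl}_n$ and $O$ has Jordan type $\lambda$, then $J_O$ is the \defi{Specht ideal} of shape $\lambda$.

\begin{theorem}\label{thm:main}
For every nilpotent orbit $O$ and every $j\geq0$ there is an isomorphism of $\D$-modules
\begin{equation}\label{eq:main}
H^j_{\ol{O}}(R)\simeq\bigoplus_{r+2a-p=j}D\left(\Tor^S_p(J_O,\Q)_a\right).
\end{equation}
The summand indexed by $p$ is isomorphic to the graded piece of weight $\dim\g+j+p$ of the mixed Hodge module $H^j_{\ol{O}}(R)$.
\end{theorem}

Thus the local cohomology groups with their weights and the $W$-equivariant Betti table of $J_O$ determine each other. When $\g=\mf{sl}_n$ we write $D_{\lambda}$ for the intersection homology $\D$-module of the orbit of Jordan type $\lambda$.

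\begin{example}\label{ex:22}
Let $\ol{O}\subset\mf{sl}_4$ be the variety of matrices with $x^2=0$. The ideal
\[J_O=\big((x_1-x_2)(x_3-x_4),\ (x_1-x_3)(x_2-x_4)\big)\]
is generated by a regular sequence. Its only syzygy has degree $4$ and spans the sign representation. Since $r=3$, the non-zero groups are
\[H^7_{\ol{O}}(R)=D_{(2,2)}\quad\mbox{and}\quad H^{10}_{\ol{O}}(R)=D_{(1,1,1,1)}.\]
\end{example}

To iterate, we need the local cohomology of the modules $D(V)$. We let $W$ act diagonally on $V\oo S$, and we let $J_Z(V)\subseteq V\oo S$ be the $S$-submodule generated by the $\chi$-isotypic components, for all irreducible $\chi$ such that $D(\chi)$ is supported in $Z$. Repeated use of the next theorem computes every group in (\ref{eq:iterated}).

\begin{theorem}\label{thm:iterated}
For every closed $G$-stable subset $Z\subseteq\NN$ and every representation $V$ of $W$ we have
\[H^j_Z(D(V))\simeq\bigoplus_{2a-p=j}D\left(\Tor^S_p(J_Z(V),\Q)_a\right).\]
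Moreover, $H^j_Z(R)\simeq H^{j-r}_Z(D(\triv))$.
\end{theorem}

The \defi{Lyubeznik number} $\lambda_{i,j}$ of $\ol{O}$ at a closed point $x$ is the number of copies of the injective hull of the residue field in $H^i_{\{x\}}(H^{\dim\g-j}_{\ol{O}}(R))$. It depends only on the local ring of $\ol{O}$ at $x$ \cite{Lyu}. Following \cite{LR}, we collect these numbers in the polynomial $L_{O,x}(q,w)=\sum\lambda_{i,j}\cdot q^i\cdot w^j$, and we write $L_O=L_{O,0}$. We let $\BB_x$ be the \defi{Springer fiber} of Borel subalgebras containing $x$. We let $f_V(t)=\sum_b\dim\Hom_W(V,C_b)\cdot t^b$ be the \defi{fake degree} of $V$, where $C=S/(S^W_+)$ is the coinvariant algebra.

\begin{theorem}\label{thm:lyub}
For every nilpotent orbit $O$ and every $x\in\ol{O}$ we have
\[L_{O,x}(q,w)=\sum_{p,a,b}\dim\Hom_W\left(\Tor^S_p(J_O,\Q)_a,H^{2b}(\BB_x,\Q)\right)\cdot q^{2N-2b}\cdot w^{2N-2a+p}.\]
At the origin this reads
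\begin{equation}\label{eq:lyub-origin}
L_O(q,w)=\sum_{p,a}f_{\Tor^S_p(J_O,\Q)_a\oo\sgn}(q^2)\cdot w^{2N-2a+p}.
\end{equation}
\end{theorem}

In Example~\ref{ex:22} we obtain $L_O(q,w)=w^5+(q^4+q^8)\c\w^8$ with the convention that the first term comes from the syzygy and the second from the generators of $J_O$.

For an arbitrary orbit these theorems are not closed formulas, since the syzygies of $J_O$ are not known in general, even in type $A$. They replace a question about infinitely generated modules in $\dim\g$ variables by one minimal free resolution in $r$ variables. Whenever that resolution is available the answer is explicit, and we work out two such situations. In the first, we write $e_i$ and $h_i$ for the elementary and complete symmetric polynomials.

\begin{theorem}\label{thm:exterior}
Suppose that $\g$ is simple, with exponents $m_1\leq\dots\leq m_r$, and that $\sigma_O=\bw^k\h$ for some $k\geq1$. Let $c$ be the codimension of $O$ in $\g$. Then
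\begin{align*}
\sum_j[H^j_{\ol{O}}(R)]\cdot q^j&=\sum_{p=0}^{r-k}\big[D(\bw^{k+p}\h)\big]\cdot q^c\cdot h_p(q^{2m_1-1},\dots,q^{2m_k-1}),\\
L_O(q,w)&=\sum_{p=0}^{r-k}e_{r-k-p}(q^{2m_1},\dots,q^{2m_r})\cdot w^{\dim O}\cdot h_p(w^{1-2m_1},\dots,w^{1-2m_k}).
\end{align*}
\end{theorem}

Here brackets denote classes in the Grothendieck group, which determine semisimple modules up to isomorphism. The case $k=1$ is the subregular orbit, whose closure is the singular locus of $\NN$. In every type its non-zero local cohomology groups are $H^{r+1+i}_{\ol{O}}(R)=D(\bw^i\h)$ for $1\leq i\leq r$.

\begin{example}\label{ex:rank}
Let $\ol{O}\subset\mf{sl}_n$ consist of the nilpotent matrices of rank at most $s$, where $s\leq n-2$. Then $m_i=i$ and $\sigma_O=\bw^{n-1-s}\h$. Setting $i=s-p$ and using Gaussian binomial coefficients, we get
\begin{align*}
\sum_j[H^j_{\ol{O}}(R)]\cdot q^j&=\sum_{i=0}^s[D_{(i+1,1^{n-1-i})}]\cdot q^{(n-s)^2+2s-i-1}\cdot\binom{n-2-i}{s-i}_{q^2},\\
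L_O(q,w)&=\sum_{i=0}^sq^{i^2+i}\cdot\binom{n-1}{i}_{q^2}\cdot w^{s^2+2s+i(2n-2s-3)}\cdot\binom{n-2-i}{s-i}_{w^2}.
\end{align*}
Multiplying the $i$-th term of $L_O$ by $(qw)^i$ produces the formula of \cite{LR} for all $n\times n$ matrices of rank at most $s$.
\end{example}

The second situation is that of the matrices with $x^k=0$, for $1\leq k<n$. The dense orbit has Jordan type $\lambda=(k,\dots,k,s)$ with $0\leq s<k$. We write $\mu'$ for the conjugate of a partition $\mu$, and $\ct(\mu)$ for the sum of $j-i$ over the boxes $(i,j)$ of $\mu$. We let $\Lambda$ be the set of partitions $\mu$ of $n$ with $\mu_1\leq k$ and with the same $(k+1)$-core as $\lambda$. For $\mu\in\Lambda$ we define
\begin{equation}\label{eq:ell}
\ell(\mu)=\sum_{1\leq i<j\leq k}\left\lfloor\frac{\mu'_i-\mu'_j+j-i}{k+1}\right\rfloor,\qquad a(\mu)=\frac{\ct(\lambda)-\ct(\mu)}{k+1}.
\end{equation}

\begin{theorem}\label{thm:power}
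Let $\ol{O}=\{x\in\mf{sl}_n:x^k=0\}$, and let $c$ be its codimension. Then
\[\sum_j[H^j_{\ol{O}}(R)]\cdot q^j=\sum_{\mu\in\Lambda}[D_{\mu}]\cdot q^{c+2a(\mu)-\ell(\mu)},\qquad L_O(q,w)=\sum_{\mu\in\Lambda}f_{\mu'}(q^2)\cdot w^{\dim O-2a(\mu)+\ell(\mu)},\]
where $f_{\mu'}$ is the fake degree of the Specht module of shape $\mu'$.
\end{theorem}

\begin{example}\label{ex:square-zero}
Let $k=2$. For $\mu=(2^i,1^{n-2i})$ we set $t=n+1-2i$. Then $\mu\in\Lambda$ exactly when $3\nmid t$. We have $\ell(\mu)=\lfloor t/3\rfloor$, and $\ct(\mu)+t^2/4$ depends only on $n$. The non-zero local cohomology groups with support in $\{x^2=0\}$ are therefore
\[H^j_{\ol{O}}(R)=D_{(2^i,1^{n-2i})},\quad\mbox{ where }\quad j=\frac{3n^2+t^2-7}{6}-\left\lfloor\frac t3\right\rfloor\quad\mbox{ and }\quad 3\nmid t.\]
The cohomological dimension is the value of $j$ at $t=n-1$ if $n\equiv2\pmod3$, and at $t=n+1$ otherwise.
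\end{example}

Other consequences need no knowledge of the resolution. Namikawa \cite{Nam} showed that $\NN$ is the only singular nilpotent orbit closure which is a complete intersection. In simply laced types, part (a) below strengthens this to a set-theoretic statement. Part (b) applies to the special orbits of $\mf{so}_{2r+1}$ and $\mf{sp}_{2r}$, which are matched by their Springer representations.

\begin{corollary}\label{cor:consequences}\
\begin{enumerate}
\item[(a)] The following are equivalent: $H^j_{\ol{O}}(R)\neq0$ for a single $j$; $\dim\sigma_O=1$; $\ol{O}$ is rationally smooth. In particular, if $\g$ is simple of type $A$, $D$ or $E$, then $\{0\}$ and $\NN$ are the only nilpotent orbit closures that are set-theoretic complete intersections.
\item[(b)] Let $O^{\vee}$ be a nilpotent orbit of the Langlands dual Lie algebra with $\sigma_{O^{\vee}}=\sigma_O$. Then the local cohomology groups with support in $\ol{O}$ and in $\ol{O^{\vee}}$ correspond to the same representations of $W$, and $L_O=L_{O^{\vee}}$.
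\end{enumerate}
\end{corollary}

Theorems~\ref{thm:main} and~\ref{thm:iterated} are derived from Theorem~\ref{thm:general}, a statement about varieties with finitely many orbits. It reads the weight filtration on local cohomology from a minimal projective resolution over a convolution algebra, and reads the Lyubeznik numbers from the linear strands of that resolution. It applies as well to determinantal varieties, to Schubert varieties in all flag varieties, and to orbit closures of Dynkin quivers (Section~\ref{subsec:other}).

The method has several sources. Kato \cite{Kat} related the weight filtration on the extension by zero of a local system to projective resolutions of standard modules, and Rider \cite{Rid} described sheaves on $\NN$ by dg-modules over $W\ltimes S$. We use Kato's idea in combination with the parity arguments of \cite{JMW} and the weight towers of \cite{Bon}. Local cohomology has been compared with syzygies before, for monomial ideals in \cite{Mus} and for Grassmannians in \cite{Per2}. To our knowledge, the identification of the local cohomology of nilpotent orbit closures with the syzygies of $J_O$ is new.

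Section~\ref{sec:prelim} collects the facts that we quote about mixed Hodge modules, Springer theory and Specht ideals. Section~\ref{sec:general} contains the general theorem, and in Section~\ref{sec:nilcone} we deduce Theorems~\ref{thm:main}, \ref{thm:iterated} and~\ref{thm:lyub}. Section~\ref{sec:closed} proves the remaining statements above, and ends with an application in the opposite direction, to the syzygies of Specht ideals.

\section{Preliminaries}\label{sec:prelim}

\subsection{Equivariant mixed Hodge modules}\label{subsec:mhm}

Let $G$ be a connected linear algebraic group acting on a complex variety $Y$. We write $\DD$ for the bounded equivariant derived category of mixed Hodge modules on $Y$, with its usual operations and weights \cite{Sai,Ach,Tub}. We write $H^j(K)$ for the cohomology modules of $K\in\DD$, which lie over the perverse cohomology sheaves. We reserve the words \defi{cohomology sheaves} for the ordinary ones. A complex $K$ has weights $\geq0$ if each $H^j(K)$ has weights $\geq j$, and this property is preserved by $*$-pushforward and by extensions. A pure complex is the direct sum of its shifted cohomology modules, and these are semisimple. We set
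\[K\tw{a}=K[-2a](-a),\]
an operation that preserves weights.

We let $\Hom^n(K,K')$ be the space of morphisms $K\to K'[n]$ between the underlying equivariant constructible complexes. It carries a mixed Hodge structure, and there is an exact sequence
\begin{equation}\label{eq:hom}
0\to\Ext^1_{\mathrm{MHS}}(\Q,\Hom^{-1}(K,K'))\to\Hom_{\DD}(K,K')\to\Hom_{\mathrm{MHS}}(\Q,\Hom^0(K,K'))\to0.
\end{equation}

For a closed $G$-stable subset $i:Z\hookrightarrow Y$ we let $\Gamma_Z=i_*i^!$. If $Y$ is closed in a smooth variety $X$, and a mixed Hodge module on $Y$ has underlying $\D_X$-module $M$, then $H^j\circ\Gamma_Z$ takes it to one with underlying $\D_X$-module $\mathcal{H}^j_Z(M)$. The structure sheaf of $X$ underlies $\Q_X[\dim X]$. If $i_y$ is the inclusion of a point, then $\mathcal{H}^i_{\{y\}}(M)$ is a sum of $\dim H^i(i_y^!M)$ copies of the injective hull of the residue field. We forget the group action when applying $i_y^!$.

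\subsection{The Springer correspondence}\label{subsec:springer}

Let $\pi:\widetilde{\NN}\to\NN$ be the Springer resolution, whose fibers are the varieties $\BB_x$, and let $L=\pi_*\Q_{\widetilde{\NN}}$. We use the following results.

\begin{enumerate}
\item[(S1)] The complex $L[2N]$ is a semisimple perverse sheaf, with endomorphism algebra $\Q[W]$. We let $L(V)=V\oo_{\Q[W]}L$, normalized so that $L(\triv)=\Q_{\NN}$. In particular $\NN$ is rationally smooth. For each orbit $O$, the complex $\IC_O$ with trivial coefficients is $L(\sigma_O)[2N]$ for a unique irreducible $\sigma_O$. The stalk of $L$ at $x$ is the representation $H^{\bullet}(\BB_x,\Q)$ of $W$, and $H^{2b}(\BB_0,\Q)=C_b$. See \cite{BM}.
\item[(S2)] The algebra $\bigoplus_a\Hom^{2a}(L,L)$ is the skew group ring $\Q[W]\ltimes S$, with $W$ in degree $0$ and the roots in degree $1$. See \cite{Lus95}, and also \cite{Kat,Rid}.
\item[(S3)] The homology of $\BB_x$ is spanned by algebraic cycles \cite{DLP}. If an irreducible local system $\EE$ on $O$ occurs in a cohomology sheaf of $L|_O$, then $\IC(O,\EE)$ is a summand of $L[2N]$ \cite[Theorem~24.8]{Lus86}.
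\end{enumerate}
We let $D(V)$ be the regular holonomic $\D$-module corresponding to $L(V)[2N]$.

\subsection{Specht ideals}\label{subsec:specht}

Let $\g=\mf{sl}_n$, so that $S$ is generated by the differences $x_i-x_j$. For the orbit $O_{\lambda}$ of Jordan type $\lambda$, the representation $\sigma_{O_\lambda}$ is the Specht module $\chi_{\lambda}$, and $d_{O_\lambda}$ equals $d_{\lambda}=\sum(i-1)\lambda_i$. The copy of $\chi_{\lambda}$ in degree $d_{\lambda}$ is spanned by the \defi{Specht polynomials}, which are the products of the Vandermonde determinants of the columns of a tableau of shape $\lambda$. We write $I_{\lambda}$ for the ideal they generate. Its Betti table is the same in $S$ and in $\Q[x_1,\dots,x_n]$.

For $\lambda=(k,\dots,k,s)$, the ideal $I_{\lambda}$ defines the locus where some $k+1$ coordinates are equal \cite{LL}. Its minimal free resolution was conjectured by Berkesch Zamaere, Griffeth and Sam \cite{BGS}, and established by Bowman, Norton and Simental \cite{BNS} as the BGG resolution of a unitary module over the rational Cherednik algebra. With the notation (\ref{eq:ell}), their result is
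\begin{equation}\label{eq:bns}
\Tor^S_p(I_{\lambda},\Q)=\bigoplus_{\mu\in\Lambda,\ \ell(\mu)=p}\chi_{\mu},\quad\mbox{ with $\chi_{\mu}$ in degree }d_{\lambda}+a(\mu).
\end{equation}

\section{Local cohomology and minimal resolutions}\label{sec:general}

In this section $G$ is a connected linear algebraic group acting on $Y$ with finitely many orbits. We fix an equivariant projective morphism $\pi:\widetilde{Y}\to Y$, where $\widetilde{Y}$ is smooth and possibly disconnected. The complex $L=\pi_*\Q_{\widetilde{Y}}$ is pure of weight $0$. We call an irreducible local system on an orbit $O$ \defi{admissible} if it occurs in a cohomology sheaf of $L|_O$, and we make two assumptions.
\begin{enumerate}
\item[(A)] The fibers of $\pi$ have no odd cohomology, and their cohomology in degree $2a$ has Hodge type $(a,a)$.
\item[(B)] For each admissible $\EE$ on $O$, some shift of $\IC(O,\EE)$ is a summand of $L$.
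\end{enumerate}
We let $\PP\subset\DD$ consist of the direct summands of finite sums of the complexes $L\tw{a}$, $a\in\mathbb{Z}$. We consider the graded algebra and the graded right modules
\[A=\bigoplus_a\Hom^{2a}(L,L),\qquad M(K)=\bigoplus_a\Hom^{2a}(L,K).\]
We will see that $M$ identifies $\PP$ with the category of finitely generated graded projective $A$-modules.

Given a morphism $d:P'\to P$ in $\PP$, we split the underlying complexes into their shifted perverse cohomology sheaves. The components
\[\partial:H^{m+1}(P')\lra H^m(P)[1]\]
of $d$ form its \defi{linear part}.

\begin{theorem}\label{thm:general}
Let $P\in\PP$ and let $Z\subseteq Y$ be closed and $G$-stable. Let $J\subseteq M(P)$ be the sum of the images of all maps $M(P')\to M(P)$, where $P'\in\PP$ is supported in $Z$. Let
\[\cdots\lra M(P_2)\lra M(P_1)\lra M(P_0)\lra J\lra0\]
be a minimal graded projective resolution. Fix $j$, and set $G_p=H^{j+p}(P_p)$.
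\begin{enumerate}
\item[(a)] The module $H^j(\Gamma_ZP)$ has weights $\geq j$, and $\gr^W_{j+p}H^j(\Gamma_ZP)\simeq G_p$ for $p\geq0$.
\item[(b)] For $y\in Y$, the space $H^i(i_y^!H^j(\Gamma_ZP))$ is isomorphic to the direct sum, over $p\geq0$, of the middle homology of
\[H^{i-1}(i_y^!G_{p+1})\overset{\partial}{\lra}H^i(i_y^!G_p)\overset{\partial}{\lra}H^{i+1}(i_y^!G_{p-1}).\]
Here $\partial$ is the linear part of the differential of the resolution, and $G_{-1}=0$.
\end{enumerate}
\end{theorem}

\subsection{Even complexes}

We say that $K\in\DD$ is \defi{even} if for each orbit $\iota:O\hookrightarrow Y$ the following holds. The cohomology sheaves of $\iota^!K$ vanish in odd degrees, and the one in degree $2a$ is a sum of admissible local systems, of Hodge type $(a,a)$.

If $P\in\PP$, then $\iota^*P$ has these properties, by (A) and proper base change. The local systems involved are rational representations of finite groups, and so they are self-dual. Since $\widetilde{Y}$ is smooth, Verdier duality then shows that $P$ is even. If $K$ is even then so is $\Gamma_ZK$. Finally, an even complex has weights $\geq0$, because it is an iterated extension of the $\iota_*\iota^!K$ and each $\iota^!K$ is pure of weight $0$.

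\begin{lemma}\label{lem:parity}
Let $P\in\PP$, let $K$ be even, and let $U\subseteq Y$ be open and $G$-stable, with complement $Z$. Then $\Hom^n(P|_U,K|_U)$ vanishes for odd $n$, and has type $(a,a)$ for $n=2a$. Moreover,
\begin{equation}\label{eq:lift}
\Hom_{\DD}(P\tw{a},K)=\Hom^{2a}(P,K),
\end{equation}
and there is an exact sequence
\begin{equation}\label{eq:ses}
0\lra\Hom^{\bullet}(P,\Gamma_ZK)\lra\Hom^{\bullet}(P,K)\lra\Hom^{\bullet}(P|_U,K|_U)\lra0.
\end{equation}
\end{lemma}

\begin{proof}
Let $\EE$ be an equivariant local system of type $(0,0)$ on an orbit $G/H$, and let $H^{\circ}$ be the identity component of $H$. Then
\[H^n_G(G/H,\EE)=\left(H^n(BH^{\circ},\Q)\oo\EE_{eH}\right)^{H/H^{\circ}}.\]
The cohomology of $BH^{\circ}$ embeds into that of the classifying space of a maximal torus. Hence this group vanishes for odd $n$, and has type $(a,a)$ for $n=2a$. Filtering both arguments by their cohomology sheaves, we get the same conclusion for $\Hom^n(\iota^*P,\iota^!K)=\Hom^n(P,\iota_*\iota^!K)$. The first assertion follows, since $K|_U$ is an iterated extension of the complexes $\iota_*\iota^!K$ for the orbits in $U$.

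Now (\ref{eq:lift}) follows from (\ref{eq:hom}). The sequence (\ref{eq:ses}) is the long exact sequence for the pair $(Z,U)$, whose connecting maps vanish for reasons of parity.
\end{proof}

The proof has two more consequences. First, odd $\Ext$ groups between equivariant local systems on an orbit vanish. Therefore the complexes underlying $\iota^*P$ and $\iota^!K$ are the direct sums of their shifted cohomology sheaves. Second, $A$ and $M(K)$ are finitely generated over $H^{\bullet}(BG,\Q)$, so $M(K)$ has a minimal graded projective resolution.

By (\ref{eq:lift}), every endomorphism of the complex underlying an object of $\PP$ lifts uniquely to $\DD$, and so do direct sum decompositions. It also follows from (\ref{eq:lift}) that $M$ is an equivalence from $\PP$ to finitely generated graded projective modules, and that
\begin{equation}\label{eq:yoneda}
\Hom_{\DD}(P,K)=\Hom_A(M(P),M(K))_0\quad\mbox{ for $P\in\PP$ and $K$ even}.
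\end{equation}

\subsection{Supports and syzygies}

By (\ref{eq:ses}), we can view $M(\Gamma_ZK)$ as a submodule of $M(K)$.

\begin{lemma}\label{lem:trace}
If $K$ is even, then $M(\Gamma_ZK)$ is the sum of the images of all maps $M(P')\to M(K)$, where $P'\in\PP$ is supported in $Z$.
\end{lemma}

\begin{proof}
A morphism $P'\to K$ factors through $\Gamma_ZK$ when $P'$ is supported in $Z$, which gives one inclusion. We prove the other by induction on the number of orbits in $Z$. Choose an orbit $\iota:O\hookrightarrow Y$ which is open in $Z$, and let $Z'=Z\setminus O$ and $U=Y\setminus Z'$.

The complex $\iota^!K$ is a sum of admissible local systems placed in even degrees. By (B), each admissible $\EE$ on $O$ is the restriction, up to shift, of an object of $\PP$ supported in $\ol{O}$. The shift is even by (A). Taking a direct sum of twists of these objects, we find $P'\in\PP$ supported in $\ol{O}$, and an isomorphism of underlying complexes $P'|_U\simeq(\Gamma_ZK)|_U$. By (\ref{eq:ses}) it extends to a morphism $g:P'\to\Gamma_ZK$.

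Let $f\in M(\Gamma_ZK)$. Applying (\ref{eq:ses}) to the pair $(L,P')$, we find $h\in M(P')$ with $f|_U=(g\circ h)|_U$. Then $f-g\circ h$ lies in $M(\Gamma_{Z'}K)$, and we conclude by induction.
\end{proof}

\begin{lemma}\label{lem:syzygy}
Let $K'\to P\overset{b}{\to}K\to K'[1]$ be a distinguished triangle, with $P\in\PP$ and $K$ even. The following are equivalent.
\begin{enumerate}
\item[(i)] The map $M(b)$ is surjective.
\item[(ii)] For each orbit $\iota:O\hookrightarrow Y$, the map $\iota^!b$ is surjective on cohomology sheaves.
\end{enumerate}
When they hold, $K'$ is even and $M(K')=\ker M(b)$.
\end{lemma}

\begin{proof}
Assume (ii). The cohomology sheaves of $\iota^!K'$ are subobjects of those of $\iota^!P$, so $K'$ is even. By Lemma~\ref{lem:parity}, the odd terms in the long exact sequence for $\Hom^{\bullet}(L,-)$ vanish. We get $0\to M(K')\to M(P)\to M(K)\to0$, which proves (i) and the last assertion.

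Assume (i). Every map from a projective module to $M(K)$ lifts to $M(P)$. By Lemma~\ref{lem:trace}, the map $M(\Gamma_{\ol{O}}P)\to M(\Gamma_{\ol{O}}K)$ is then surjective. Restricting to the complement of $\ol{O}\setminus O$ and using (\ref{eq:ses}), we see that
\[\Hom^{\bullet}(\iota^*L,\iota^!P)\lra\Hom^{\bullet}(\iota^*L,\iota^!K)\]
is surjective. By the definition of admissibility, $\iota^!K$ is a summand of a sum of shifts of $\iota^*L$. Hence the identity of $\iota^!K$ lifts to $\iota^!P$. This makes $\iota^!b$ a split surjection of underlying complexes, and (ii) follows.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:general}}

Let $K_0=\Gamma_ZP$. It is even, and $M(K_0)=J$ by Lemma~\ref{lem:trace}. Using (\ref{eq:yoneda}) and Lemma~\ref{lem:syzygy} repeatedly, we construct distinguished triangles
\begin{equation}\label{eq:tower}
K_{p+1}\overset{a_p}{\lra}P_p\overset{b_p}{\lra}K_p\lra K_{p+1}[1],
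\end{equation}
where $K_p$ is even and $M(K_p)$ is the $p$-th syzygy module of $J$. The differential of the resolution is induced by $d_p=a_p\circ b_{p+1}:P_{p+1}\to P_p$.

\begin{proof}[Proof of (a)]
We first show that $H^m(d_p)=0$ for all $m$. If not, then by semisimplicity there are simple perverse summands of $H^m(P_{p+1})$ and $H^m(P_p)$ between which $d_p$ induces an isomorphism. Their shifts are direct summands of $P_{p+1}$ and $P_p$ in $\PP$. The corresponding component of $M(d_p)$ is an isomorphism of non-zero projective modules, which contradicts minimality.

Next we show that $H^m(a_p)=0$. Its target $H^m(P_p)$ is pure of weight $m$, and morphisms are strict for weights. It is therefore enough to show that $\gr^W_mH^m(a_p)=0$. Consider the exact sequence
\[H^m(P_{p+1})\lra H^m(K_{p+1})\lra H^{m+1}(K_{p+2}).\]
The last term has weights $\geq m+1$, since $K_{p+2}$ is even. Thus $H^m(P_{p+1})$ surjects onto $\gr^W_mH^m(K_{p+1})$, and the claim follows from $H^m(d_p)=0$.

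The triangles (\ref{eq:tower}) now give short exact sequences
\begin{equation}\label{eq:weight-ses}
0\lra H^m(P_p)\lra H^m(K_p)\lra H^{m+1}(K_{p+1})\lra0.
\end{equation}
The first term is pure of weight $m$, and the last has weights $\geq m+1$. By induction on $p$ we obtain
\begin{equation}\label{eq:quotient}
H^j(K_0)/W_{j+p-1}\simeq H^{j+p}(K_p),
\end{equation}
and the part of weight $j+p$ of this module is $H^{j+p}(P_p)=G_p$.
\end{proof}

\begin{proof}[Proof of (b)]
We begin by identifying the extensions between consecutive weights. Let $f:B\to B'$ be a morphism with $H^{\bullet}(f)=0$. The $m$-th cohomology of its cone is an extension, with class
\[e_m(f)\in\Ext^1(H^{m+1}(B),H^m(B')).\]
A commutative square extends to a morphism of cones, so
\[e_m(g\circ f\circ h)=H^m(g)\circ e_m(f)\circ H^{m+1}(h).\]
Take $f=d_p$, let $h$ be the inclusion of $H^{m+1}(P_{p+1})[-m-1]$, and let $g$ be the projection to $H^m(P_p)[-m]$. This shows that $e_m(d_p)=\pm\partial$.

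On the other hand, $e_m(a_p)$ is the class of (\ref{eq:weight-ses}), and $H^{m+1}(b_{p+1})$ is the inclusion of the part of weight $m+1$ into $H^{m+1}(K_{p+1})$. So $e_m(d_p)$ is the class of $W_{m+1}H^m(K_p)$. Taking $m=j+p$ in (\ref{eq:quotient}), we conclude that $W_{j+p+1}/W_{j+p-1}$ is the extension of $G_{p+1}$ by $G_p$ with class $\pm\partial$.

We now apply $i_y^!$ to the weight filtration of $H^j(K_0)$. We get a spectral sequence of mixed Hodge structures whose first page consists of the groups $H^i(i_y^!G_p)$, with first differential $\pm\partial$. The complex $G_p[-j-p]$ is a summand of the even complex $P_p$, so $H^i(i_y^!G_p)$ is pure of weight $i+j+p$. The $s$-th differential goes from a subquotient of $H^i(i_y^!G_p)$ to one of $H^{i+1}(i_y^!G_{p-s})$. These have different weights when $s\geq2$, so the spectral sequence degenerates at the second page.
\end{proof}

\subsection{Determinantal varieties, Schubert varieties and quivers}\label{subsec:other}

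Suppose that $Y$ is smooth of dimension $e$, and that $\Q_Y\in\PP$. For $P=\Q_Y$, part (a) of Theorem~\ref{thm:general} gives the composition factors and weights of every $\mathcal{H}^j_Z(\mathcal{O}_Y)$. Part (b) gives the Lyubeznik numbers
\[\lambda_{i,j}(\mathcal{O}_{Z,y})=\dim H^i(i_y^!H^{2e-j}(\Gamma_Z\Q_Y)).\]
The hypotheses hold in the following cases. In each of them the stabilizers are connected and the intersection complex of every orbit occurs in $L$, which gives (B) and $\Q_Y\in\PP$.
\begin{itemize}
\item $Y$ is a space of matrices with the action by row and column operations, and $\widetilde{Y}$ is the union of the standard resolutions of the determinantal varieties. The fibers are Grassmannians.
\item $Y$ is a full flag variety with the action of a Borel subgroup, and $\widetilde{Y}$ is a union of Bott--Samelson resolutions, one for each Schubert variety. The fibers are paved by affine spaces \cite{Gau}, and $A$ is an endomorphism algebra of Soergel bimodules. Schubert varieties in partial flag varieties reduce to this case by smooth pullback.
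\item $Y$ is a representation space of a Dynkin quiver, and $\widetilde{Y}$ is Lusztig's variety of representations with a composition series \cite{Lus90}. The fibers are paved by affine spaces \cite{Zho}, and $A$ is a quiver Hecke algebra \cite{VV}.
\end{itemize}
The maps $\partial$ vanish when the category of equivariant $\D$-modules is semisimple, as it is for non-square matrices. For square matrices they record the non-split extensions found in \cite{LR}.

\section{Local cohomology on the nilpotent cone}\label{sec:nilcone}

We apply Section~\ref{sec:general} to the Springer resolution, for which (A) and (B) hold by (S3). By (S2) we have $A=\Q[W]\ltimes S$, so a graded $A$-module is a $W$-equivariant graded $S$-module. We have
\[M(L(V)\tw{a})=V\oo S(-a),\]
and every object of $\PP$ is a sum of complexes $L(V)\tw{a}$. A minimal projective resolution of a module $J$ over $A$ is an equivariant minimal free resolution over $S$. Its terms correspond to
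\begin{equation}\label{eq:Pp}
P_p=\bigoplus_aL\left(\Tor^S_p(J,\Q)_a\right)\tw{a}.
\end{equation}

\subsection{The proof of Theorem~\ref{thm:iterated}}

Let $P=L(V)$. The indecomposable objects of $\PP$ supported in $Z$ are the $L(\chi)\tw{a}$ with $D(\chi)$ supported in $Z$. A map $\chi\oo S(-a)\to V\oo S$ is the same as a $W$-linear map $\chi\to V\oo S_a$. The module $J$ of Theorem~\ref{thm:general} is therefore $J_Z(V)$.

The complex $L(V')\tw{a}$ has a single non-zero cohomology module, in degree $2N+2a$, with underlying $\D$-module $D(V')$. The group $H^j_Z(D(V))$ underlies $H^{2N+j}(\Gamma_ZP)$. By Theorem~\ref{thm:general}(a) and (\ref{eq:Pp}), we get the following isomorphism of $\D$-modules, where the right side is zero if $j+p$ is odd:
\begin{equation}\label{eq:gr}
\gr^W_{2N+j+p}H^{2N+j}(\Gamma_ZL(V))\simeq D\left(\Tor^S_p(J_Z(V),\Q)_{(j+p)/2}\right).
\end{equation}
By Lemma~\ref{lem:parity} we have $\Hom^1(L,L)=0$. There are thus no non-split extensions between summands of $L[2N]$ in the category of equivariant perverse sheaves. It follows that $H^j_Z(D(V))$ is the direct sum of the modules (\ref{eq:gr}), which is the first assertion.

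Since $\NN$ is rationally smooth, its dualizing complex is $\Q_{\NN}[4N](2N)$. It has codimension $r$ in $\g$, so
\begin{equation}\label{eq:cone}
\Gamma_{\NN}\Q_{\g}=\Q_{\NN}\tw{r}=L(\triv)\tw{r}.
\end{equation}
Applying $\Gamma_Z$ and using $\dim\g=2N+r$, we get
\begin{equation}\label{eq:shift}
H^j(\Gamma_Z\Q_{\g}[\dim\g])=H^{2N+j-r}(\Gamma_ZL(\triv))(-r),
\end{equation}
which proves the second assertion.\qed

\subsection{The proof of Theorem~\ref{thm:main}}

It remains to identify the ideal attached to an orbit closure. By definition $J_{\ol{O}}(\triv)$ involves all the representations supported in $\ol{O}$, but one copy of one of them suffices.

\begin{proposition}\label{prop:ideal}
The ideal $J_{\ol{O}}(\triv)$ is generated by one copy of $\sigma_O$ in degree $d_O$, and it is equal to $J_O$.
\end{proposition}

\begin{proof}
Let $\delta=\dim O=2N-2d_O$ and let $K=\Gamma_{\ol{O}}\Q_{\NN}$, so that $M(K)=J_{\ol{O}}(\triv)$. Since $\NN$ is rationally smooth, the complex underlying $K$ is $\omega_{\ol{O}}[-4N]$, where $\omega$ denotes the dualizing complex.

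The natural map $\Q_{\ol{O}}\to\IC_O[-\delta]$ is injective on the cohomology of every stalk. Indeed, the zeroth cohomology sheaf of the target is the ordinary direct image of $\Q_O$, and the map is the inclusion of the constant sections. Its Verdier dual $\IC_O[\delta]\to\omega_{\ol{O}}$ is therefore surjective on cohomology sheaves after applying $\iota^!$, for every orbit $\iota:O'\hookrightarrow\NN$.

We have $\IC_O[\delta-4N]=L(\sigma_O)[-2d_O]$. After shifting by $-4N$ and using (\ref{eq:lift}), the dual map becomes a morphism
\begin{equation}\label{eq:generator}
b:L(\sigma_O)\tw{d_O}\lra K
\end{equation}
satisfying condition (ii) of Lemma~\ref{lem:syzygy}. Hence $M(b):\sigma_O\oo S(-d_O)\to J_{\ol{O}}(\triv)$ is surjective. This proves the first assertion, and also the inclusion $J_{\ol{O}}(\triv)\subseteq J_O$. The reverse inclusion holds because $D(\sigma_O)$ is supported in $\ol{O}$.
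\end{proof}

Theorem~\ref{thm:iterated} and Proposition~\ref{prop:ideal} give (\ref{eq:main}). By (\ref{eq:gr}) and (\ref{eq:shift}), the summand indexed by $p$ has weight $2N+(j-r)+p+2r=\dim\g+j+p$.\qed

\subsection{The proof of Theorem~\ref{thm:lyub}}

By (\ref{eq:main}), the module $H^{\dim\g-j}_{\ol{O}}(R)$ is the direct sum of the modules $D(\Tor^S_p(J_O,\Q)_a)$ with $j=2N-2a+p$. It suffices to compute $H^i_{\{x\}}(D(V))$ for a representation $V$. The perverse sheaf $L(V)[2N]$ is self-dual, so by (S1) we have
\[\dim H^i(i_x^!L(V)[2N])=\dim H^{-i}(i_x^*L(V)[2N])=\dim\Hom_W(V,H^{2N-i}(\BB_x,\Q)).\]
This vanishes for odd $i$, and setting $i=2N-2b$ gives the first formula. For $x=0$ we use $H^{2b}(\BB_0,\Q)=C_b$ and the duality $C_b\simeq C_{N-b}\oo\sgn$ to obtain (\ref{eq:lyub-origin}).\qed

\section{Closed formulas and applications}\label{sec:closed}

We write $c=r+2d_O$ for the codimension of $O$ in $\g$. By Theorems~\ref{thm:main} and~\ref{thm:lyub}, a summand $V$ of $\Tor^S_p(J_O,\Q)$ in degree $d_O+a$ contributes
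\begin{equation}\label{eq:contribution}
D(V)\ \mbox{ to }\ H^{c+2a-p}_{\ol{O}}(R),\quad\mbox{ and }\quad f_{V\oo\sgn}(q^2)\cdot w^{\dim O-2a+p}\ \mbox{ to }\ L_O(q,w).
\end{equation}

\subsection{The proof of Theorem~\ref{thm:exterior}}

We identify $\h$ with its dual and with its rational form. Let $u_1,\dots,u_r\in S$ be basic invariants, with $\deg u_i=m_i+1$. By Solomon's theorem \cite{Sol}, the module $(S\oo\bw^i\h)^W$ is free over $S^W$, with basis the products of $i$ distinct differentials $du_j$. In particular,
\begin{equation}\label{eq:solomon}
f_{\bigwedge^i\h}(t)=e_i(t^{m_1},\dots,t^{m_r}).
\end{equation}
A copy of $\bw^k\h$ of lowest degree in $S$ is spanned by the coefficients of $du_1\wedge\dots\wedge du_k$. By Proposition~\ref{prop:ideal}, the ideal $J_O$ is generated by the maximal minors of the $k\times r$ Jacobian matrix of $u_1,\dots,u_k$, and $d_O=m_1+\dots+m_k$.

The ideal $J_O$ contains every copy of $\bw^k\h$. It therefore contains all the $k\times k$ minors of the Jacobian matrix of $u_1,\dots,u_r$. So the quotient map $\h\to\h/W$ has rank at most $k-1$ on the zero locus of $J_O$. By generic smoothness, the image of this locus has dimension at most $k-1$. As the quotient map is finite, $J_O$ has height at least $r-k+1$.

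It follows that the Eagon--Northcott complex resolves $J_O$. This complex is $W$-equivariant, and it is minimal since the entries of the matrix have positive degree. Its $p$-th term, for $0\leq p\leq r-k$, is generated by one copy of $\bw^{k+p}\h$ for each multiset $\{i_1,\dots,i_p\}$ of elements of $\{1,\dots,k\}$. That copy lies in degree $d_O+m_{i_1}+\dots+m_{i_p}$. Both formulas now follow from (\ref{eq:contribution}), (\ref{eq:solomon}) and the isomorphism $\bw^{k+p}\h\oo\sgn\simeq\bw^{r-k-p}\h$.\qed

\subsection{The proof of Theorem~\ref{thm:power}}

By Proposition~\ref{prop:ideal} and Section~\ref{subsec:specht} we have $J_O=I_{\lambda}$. We substitute (\ref{eq:bns}) into (\ref{eq:contribution}), and use $\chi_{\mu}\oo\sgn=\chi_{\mu'}$.\qed

\subsection{The proof of Corollary~\ref{cor:consequences}}

The generators of $J_O$ give $H^c_{\ol{O}}(R)\neq0$. If $\dim\sigma_O>1$ then $J_O$ is not principal, so it has a minimal first syzygy, of degree $d_O+a$ with $a\geq1$. By (\ref{eq:contribution}) we get a second non-zero group, in degree $c+2a-1>c$.

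If $\dim\sigma_O=1$, then the morphism $b$ in (\ref{eq:generator}) induces an isomorphism on $M$. By Lemma~\ref{lem:syzygy}, it sits in a triangle whose third term $K'$ is even and has $M(K')=0$. Applying the same lemma to $0\to K'$, we see that $\iota^!K'=0$ for every orbit, so $K'=0$. Dually, $\Q_{\ol{O}}\simeq\IC_O[-\dim O]$, which means that $\ol{O}$ is rationally smooth. Finally, if $\ol{O}$ is rationally smooth then $\omega_{\ol{O}}$ is a shifted perverse sheaf, and there is a single non-zero local cohomology group.

A set-theoretic complete intersection has a single non-zero local cohomology group. In types $A$, $D$ and $E$ the only characters of $W$ of dimension one are $\triv$ and $\sgn$. They correspond to $\NN$ and $\{0\}$, both of which are complete intersections. This proves (a).

For (b), the two Lie algebras have the same reflection representation of $W$, hence the same $S$, $r$ and $N$. The ideal $J_O$ depends only on $\sigma_O$, so the right sides of (\ref{eq:main}) and (\ref{eq:lyub-origin}) involve the same representations for $O$ and for $O^{\vee}$.\qed

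\subsection{Row and column removal for Specht ideals}

Local cohomology is compatible with smooth pullback, and Theorem~\ref{thm:main} turns this into a statement about syzygies. We let $\beta_{p,a}(\lambda,\mu)$ be the multiplicity of $\chi_{\mu}$ in $\Tor^S_p(I_{\lambda},\Q)_{d_{\lambda}+a}$. Since local cohomology is supported in $\ol{O}_{\lambda}$, it vanishes unless $\mu\leq\lambda$ in the dominance order.

\begin{corollary}
Suppose that $\mu\leq\lambda$ have the same first $s$ rows and the same first $t$ columns. Let $\bar\mu$ and $\bar\lambda$ be the partitions obtained by erasing these rows and columns. Then $\beta_{p,a}(\lambda,\mu)=\beta_{p,a}(\bar\lambda,\bar\mu)$ for all $p$ and $a$.
\end{corollary}

\begin{proof}
For a variety $Z$ of dimension $\delta$, we let $\Omega_Z=\omega_Z[-\delta](-\delta)$. When $Z=\ol{O}_{\lambda}$ we have $\Gamma_Z\Q_{\g}[\dim\g]=\Omega_Z[-c](-c)$. By Theorem~\ref{thm:main}, the number $\beta_{p,a}(\lambda,\mu)$ is the multiplicity of $\IC_{O_{\mu}}$ in
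\begin{equation}\label{eq:intrinsic}
\gr^W_{\delta+2a}H^{2a-p}(\Omega_Z).
\end{equation}
The formation of (\ref{eq:intrinsic}) commutes with $f^*[e]$ for every smooth morphism $f$ of relative dimension $e$.

By Kraft and Procesi \cite{KP81}, there is a pointed variety $(T,y)$ with smooth morphisms to $\ol{O}_{\lambda}$ and to $\ol{O}_{\bar\lambda}$, taking $y$ into $O_{\mu}$ and into $O_{\bar\mu}$ respectively. Nilpotent orbit closures in type $A$ are normal and are singular along their boundary \cite{KP79,KP81}. So for $\mu\leq\nu\leq\lambda$, the pullback of $\IC_{O_{\nu}}$ is simple near $y$, and its support is smooth at $y$ exactly when $\nu=\mu$. The same holds for the barred partitions. Both multiplicities therefore count the composition factors of (\ref{eq:intrinsic}), taken for $Z=T$, whose support passes through $y$ and is smooth there.
\end{proof}

\end{document}
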